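\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title{The derivative loss in the local isometric embedding of negatively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the local isometric embedding in $\re^3$ of a two-dimensional metric of class $C^n$ with strictly negative Gauss curvature. The classical theory yields an embedding of class $C^{n-1}$. We investigate how much of this loss of one derivative is necessary, and we show that the optimal loss tends to $5/7$ as $n\to+\infty$.

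For every $n\geq 6$ we construct embeddings that lose less than one derivative. When $n$ is large they are of class $C^{n-1,\alpha}$ for all $\alpha<2/7$. They come from a random choice of the asymptotic lines, and their regularity follows from square function estimates for cones over the moment curve.

In the opposite direction, for a generic negatively curved metric of class $C^n$, no open set has an isometric immersion of class $C^{n-1,\alpha}$ with $\alpha>2/7+1/(2n-6)$.

\medskip
\noindent{\bf Mathematics Subject Classification 2020 (MSC2020):} 53A05, 35L60, 35B65, 42B20.
\end{abstract}

\section{Introduction}

Let us consider the system
\begin{equation}
\partial_iX\cdot\partial_jX=g_{ij},\qquad i,j\in\{1,2\},
\label{eqn:iso}
\end{equation}
where $g$ is a given Riemannian metric near the origin of $\re^2$, and the unknown $X$ takes values in $\re^3$. Its solutions are the isometric immersions of $g$, and each of them is an embedding near the origin. We assume that $g$ is of class $C^n$, and we ask how regular the best local solution is.

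\paragraph{\textmd{\textit{Previous literature}}}

In high codimension there is no loss of regularity. J.~Nash~\cite{Nash} proved that metrics of class $C^n$, with $n\geq3$, have isometric embeddings of class $C^n$. In $\re^3$ the answer depends on the sign of the Gauss curvature $K$ (see the monograph~\cite{HanHong}).
\begin{itemize}
\item If $K>0$ the problem is elliptic, and nothing is lost in the H\"older scale. Metrics of class $C^{n,\alpha}$, with $n\geq2$ and $0<\alpha<1$, have local embeddings of the same class (see~\cite{Sabitov}).

\item If $K$ vanishes somewhere, there may be no regular local solution at all. A.~V.~Pogorelov~\cite{Pogorelov} found a metric of class $C^{2,1}$ without local immersions of class $C^2$. The recent preprints~\cite{OpenAI} and~\cite{C2} give smooth metrics without local immersions of class $C^\infty$ and $C^2$, respectively.

\item If $K<0$ the problem is strictly hyperbolic. The method of characteristics gives embeddings of class $C^{n-1}$ for $n\geq4$. This theory goes back to the 1950s (see P.~Hartman and A.~Wintner~\cite{HW}, and the survey by E.~G.~Poznyak~\cite{Poznyak}).
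\end{itemize}

The hyperbolic theory leaves two questions open: whether some loss is necessary, and whether it must be a whole derivative. Neither is answered by studying a single Cauchy problem, because (\ref{eqn:iso}) comes without Cauchy data. A counterexample must exclude all data at once, while an existence theorem may adapt the data to the metric. In the range of $n$ considered here we know of no earlier answer to either question.

\paragraph{\textmd{\textit{Our contribution}}}

We answer both questions for every $n\geq6$. Let $\LL(n)$ be the optimal loss (Definition~\ref{defn:loss}). Theorems~\ref{thm:existence} and~\ref{thm:counter} imply that $1/2<\LL(n)<1$, and that
$$\frac57-\frac1{2(n-3)}\leq\LL(n)\leq\frac57\qquad\text{when $n$ is large.}$$
Thus $5/7$ is the best bound for the loss that is valid for all large $n$. We do not compute $\LL(n)$ for any single $n$, for which an interval of length $O(1/n)$ remains.

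\paragraph{\textmd{\textit{Overview of the technique}}}

The Codazzi equations transport the slope of each family of asymptotic lines along the other family. At top order the source is a continuous function $h$, essentially a derivative of order $n-2$ of the curvature. An immersion is of class $C^{n-1,\alpha}$ when the integrals of $h$ along the asymptotic lines are $\alpha$-H\"older continuous with respect to the line. The obstruction is therefore a resonance, in which an asymptotic line follows a crest of a fast oscillation of $h$.
\begin{itemize}
\item For existence, we show that in a typical foliation the integral along \emph{every} leaf of the component of $h$ with frequency $\lambda$ is at most about $\lambda^{-2/7}$. The main external tools are the square function estimates of L.~Guth and D.~Maldague~\cite{GM} and the local smoothing estimate in the plane~\cite{GWZ,GLMX}.

\item For the counterexamples, we arrange the crests so that \emph{every} foliation has a leaf that follows one of them for a length close to $\lambda^{-2/7}$. A Baire category argument then gives the metric.
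\end{itemize}

\paragraph{\textmd{\textit{Related problems}}}

Resonant oscillations of the coefficients have been the standard source of derivative loss in hyperbolic equations since~\cite{DGCS}. The passage from one oscillating block to a residual set of counterexamples is used in that context in~\cite{GG}. The smoothing effect of averaging along a typical curve appears, for very irregular curves, in~\cite{CG}. Local smoothing for families of plane curves with many parameters is studied by decoupling in~\cite{CGY}. We need an estimate at the smaller exponent~7, and we include its derivation from~\cite{GM,GLMX}.

\paragraph{\textmd{\textit{Structure of the paper}}}

Section~\ref{sec:statements} contains the statements. Section~\ref{sec:curves} deals with integrals along typical curves, and involves no geometry. The embeddings are constructed in section~\ref{sec:existence}, and the counterexamples in section~\ref{sec:counter}.

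\section{Statements}\label{sec:statements}

\subsection{Notation and definitions}

We write $U\lesssim V$ when $U\leq CV$ with a constant that does not depend on the frequency $\lambda$, nor on the functions and intervals being estimated. Estimates containing $\lambda^\ep$ hold for every $\ep>0$, with a constant that depends on $\ep$.

\begin{defn}[Admissible metrics]
We denote by $\G^n$ the set of Riemannian metrics of class $C^n$ on the closed unit disk whose Gauss curvature is negative at every point. It is an open subset of a Banach space with respect to the $C^n$ norm.
\end{defn}

\begin{defn}[Optimal loss]\label{defn:loss}
For $n\geq6$, we denote by $\LL(n)$ the infimum of all $\sigma\in(0,1]$ such that every $g\in\G^n$ has an isometric embedding in $\re^3$ of class $C^{n-1,1-\sigma}$ in some neighborhood of the origin. Here $C^{n-1,0}$ means $C^{n-1}$.
\end{defn}

Our results involve the exponents
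\begin{equation}
\alpha_n:=\begin{cases}\dfrac27-\dfrac6{7(n-2)}&\text{if }6\leq n<5490,\\[2ex]
\dfrac27&\text{if }n\geq5490,\end{cases}
\qquad\qquad
\beta_n:=\frac27+\frac1{2(n-3)}.
\label{defn:exponents}
\end{equation}
The value 5490 has not been optimized. For all $n\geq6$ one has $1/14\leq\alpha_n<\beta_n<1/2$.

\subsection{Positive result -- Existence of embeddings}

\begin{thm}[Loss of less than one derivative]\label{thm:existence}
Let $n\geq6$ be an integer, and let $g\in\G^n$.

Then some neighborhood of the origin has an isometric embedding in $\re^3$ that is of class $C^{n-1,\alpha}$ for every $\alpha\in(0,\alpha_n)$.
\end{thm}

\begin{rmk}
The proof shows that almost every element of an explicit family of Cauchy data, depending on $2(n-3)$ parameters, gives such an embedding. The exceptional set depends on $g$.
\end{rmk}

\subsection{Negative result -- Counterexamples}

\begin{thm}[Unavoidable loss]\label{thm:counter}
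Let $n\geq6$ be an integer.

Then there is a residual set of metrics $g\in\G^n$ for which no nonempty open subset of the disk has an isometric immersion in $\re^3$ of class $C^{n-1,\alpha}$ with $\alpha>\beta_n$. In particular, these metrics have no local isometric immersion of class $C^n$.
\end{thm}

The two theorems together give the asymptotic value of the loss.

\begin{cor}[The optimal constant]
For every $n\geq6$ one has $1-\beta_n\leq\LL(n)\leq1-\alpha_n$. In particular
$$\lim_{n\to+\infty}\LL(n)=\sup_{n\geq5490}\LL(n)=\frac57.$$
\end{cor}

\section{Integrals along typical curves}\label{sec:curves}

For $\lambda>0$, let $\B_\lambda$ be the set of Borel functions $f(t,y)$ on $[0,1]\times\re$ with $|f|\leq1$, such that each $f(t,\cdot)$ is continuous and has Fourier support in $\{\lambda/2\leq|\eta|\leq2\lambda\}$. This set is invariant under three operations:
\begin{itemize}
\item the \emph{shears} $f(t,y)\mapsto f(t,y+P(t))$, where $P$ is any Borel function,
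\item multiplication by Borel functions of $t$ of modulus at most~1,
\item the map $f\mapsto f_i:=(2\lambda)^{-i}\partial_y^if$, by Bernstein's inequality.
\end{itemize}

We denote by $\D_d$ the family of dyadic intervals of length $d$ in $[0,1]$, and by $t_J$ the left endpoint of $J$. We identify $a=(a_0,\ldots,a_3)\in\re^4$ with the polynomial $a\cdot\gamma(t)$, where
$$\gamma(t):=(1,t,t^2/2,t^3/6).$$
Every $\xi\in\re^4$ can be written as $\xi=\sum_{j=0}^3c_j(\xi,t)\gamma^{(j)}(t)$, and Taylor's formula gives
\begin{equation}
c_j(\xi,t')=\sum_{i\leq j}c_i(\xi,t)\frac{(t-t')^{j-i}}{(j-i)!}.
\label{eqn:base}
\end{equation}

\subsection{Known estimates and first consequences}

The first result that we quote is the square function estimate for the Taylor cones of order $0$ and $1$ in $\re^4$. Up to a dilation, it is \cite[Proposition~2.1]{GM}, whose hypothesis is established in \cite[Propositions~1.1 and~1.2]{GM}. The exponent~7 was first obtained, for the moment curve in $\re^3$, in~\cite{Maldague}.

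\begin{known}[Guth and Maldague]\label{thm:GM}
Let $(m,r)$ be either $(0,7)$ or $(1,4)$, and let $\Gamma\geq2$ and $\mu>0$. For each $J\in\D_d$, let $u_J$ be a Schwartz function on $\re^4$ such that every $\xi$ in its Fourier support satisfies
$$\max_{0\leq j\leq3}\frac{|c_j(\xi,t_J)|}{\mu d^j}\leq\Gamma
\qquad\text{and}\qquad
\max_{0\leq j\leq m}\frac{|c_j(\xi,t_J)|}{\mu d^j}\geq\frac1\Gamma.$$
Then $\|\sum_Ju_J\|_r\leq C_{\Gamma,\ep}\,d^{-\ep}\,\|(\sum_J|u_J|^2)^{1/2}\|_r$ for every $\ep>0$.
\end{known}

The second one is the local smoothing estimate of L.~Guth, H.~Wang and R.~Zhang~\cite{GWZ}, in the case of parabolas.

\begin{known}[Local smoothing]\label{thm:LS}
Let $\chi\in C_c^\infty(\re)$, let $\Omega\subseteq\re^2$ be bounded, and let $\lambda\geq1$. If the Fourier transform of $f\in L^4(\re^2)$ vanishes in the ball $\{|\eta|<\lambda/4\}$, then
$$\int_1^2\!\int_\Omega\left|\int f\left(x_1+s,x_2+\frac{\sigma s^2}2\right)\chi(s)\,ds\right|^4dx\,d\sigma\lesssim\lambda^{-2+\ep}\|f\|_4^4.$$
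\end{known}

This is a case of \cite[Theorem~1.4]{GLMX}. Indeed, by stationary phase the inner integral is, up to a smoothing term, a Fourier integral operator with symbol of order $-1/2$. Its phase $x\cdot\eta-\eta_1^2/(2\sigma\eta_2)$ satisfies the cinematic curvature condition.

\begin{lemma}[Lines and parabolas]
Let $f\in\B_\lambda$. For every $\lambda>0$ and every interval $J\subseteq[0,1]$,
\begin{equation}
\int_{[0,1]^2}\left|\int_Jf(t,a_0+a_1t)\,dt\right|^2da\lesssim\frac{|J|}\lambda.
\label{est:L2}
\end{equation}
For every $\lambda\geq1$ and every bounded Borel function $\omega$,
\begin{equation}
\int_{[0,1]^3}\left|\int_0^1\omega(t)f\left(t,a_0+a_1t+\frac{a_2t^2}2\right)dt\right|^4da\lesssim\lambda^{-2+\ep}\|\omega\|_4^4.
\label{est:L4}
\end{equation}
\end{lemma}

\begin{proof}
Estimate (\ref{est:L2}) is trivial if $\lambda\leq1$, so let $\lambda\geq1$. Take a Schwartz function $\varphi$ whose Fourier transform equals~1 for $1/2\leq|\eta|\leq2$ and vanishes for $|\eta|\leq1/4$. Let $f^\sharp(t,\cdot)$ be the convolution of $\lambda\varphi(\lambda\,\cdot)$ with $1_{[-4,4]}f(t,\cdot)$. These functions are bounded in $L^2(\re)$ and in $L^4(\re)$, and $|f-f^\sharp|\lesssim1/\lambda$ for $|y|\leq3$. The error is admissible in both estimates.

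Applying Plancherel's theorem in $a_0$ and then in $a_1$, we find
$$\int_{\re^2}\left|\int_Jf^\sharp(t,a_0+a_1t)\,dt\right|^2da=C\int_J\int_\re\frac{|\widehat{f^\sharp}(t,\eta)|^2}{|\eta|}\,d\eta\,dt\lesssim\frac{|J|}\lambda,$$
which gives (\ref{est:L2}).

In (\ref{est:L4}), after a preliminary shear we may integrate over $a_2\in[1,2]$. We write the parabola as $x_2+a_2(t-x_1)^2/2$. The change of variables $(a_0,a_1)\mapsto(x_1,x_2)$ has Jacobian comparable to~1. It remains to apply Theorem~\ref{thm:LS} to $\omega f^\sharp$, extended by zero, with $\chi=1$ on $[0,2]$.
\end{proof}

By shearing, the same estimates hold on every translate of the unit cube.

\subsection{Cubic curves}

The next proof is a high-low argument in the style of~\cite{Maldague,GM}.

\begin{prop}[Seventh moment]\label{prop:L7}
For every $\lambda\geq4$ and every $f\in\B_\lambda$,
$$\int_{[0,1]^4}\left|\int_0^1f(t,a\cdot\gamma(t))\,dt\right|^7da\lesssim\lambda^{-3+\ep}.$$
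\end{prop}

\begin{proof}
Let $\ell\leq1$ be a power of~2 comparable to $\lambda^{-1/3}$. Let $\psi$ be a Schwartz function with $|\psi|\geq1$ on $[0,1]^4$ and with Fourier support in the unit ball. For $\theta\in\D_\ell$ we set
$$F_\theta(a):=\int_\theta f(t,a\cdot\gamma(t))\,dt,\qquad\qquad e_\theta:=\ell^{-2}|\psi F_\theta|^2,$$
so that $0\leq e_\theta\lesssim1$. The frequencies of $\psi F_\theta$ lie within distance~1 of the points $\eta\gamma(t)$ with $t\in\theta$ and $\lambda/2\leq|\eta|\leq2\lambda$. Hence they satisfy $|c_0|\geq\lambda/4$ and $|c_j(\xi,t_\theta)|\lesssim\lambda\ell^j$. It follows that, for an absolute constant $C_0$, the frequencies of $e_\theta$ satisfy
\begin{equation}
|c_j(\xi,t_\theta)|\leq C_0\lambda\ell^j\qquad\forall j\in\{0,1,2,3\}.
\label{est:support}
\end{equation}
By Theorem~\ref{thm:GM} with $m=0$, the integral in the statement is $\lesssim\lambda^\ep\ell^7\int(\sum e_\theta)^{7/2}$. Therefore it is enough to show that
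\begin{equation}
\Big\|\sum_\theta e_\theta\Big\|_2^2+\Big\|\sum_\theta e_\theta\Big\|_4^4\lesssim\lambda^{-2/3+\ep}.
\label{est:goal}
\end{equation}

We allow each $e_\theta$ to be translated by its own vector $b_\theta\in\re^4$. For every dyadic interval $I$ with $|I|\geq\ell$ we set
$$E_I:=\sum_{\theta\subseteq I}e_\theta(\cdot+b_\theta),\qquad
A(I):=\sup_{(b_\theta)}\|E_I\|_4^4,\qquad
B(I):=\sup_{(b_\theta)}\|E_I\|_2^2.$$
These quantities are finite. Since $e_\theta\geq0$, we have $\sum_{I\in\D_d}B(I)\leq B([0,1])$ for each $d$.

\paragraph{\textmd{\textit{Estimate of $B$}}}
We tile $\re^4$ by unit cubes $Q$, and we call $\omega_{Q,\theta}$ the supremum of $|\psi(\cdot+b_\theta)|$ on $Q$. With independent random signs,
$$\int_QE_{[0,1]}^2\leq\ell^{-4}\,\mathbb E\int_Q\Big|\sum_\theta\pm\omega_{Q,\theta}F_\theta(a+b_\theta)\Big|^4da
\lesssim\ell^{-4}\lambda^{-2+\ep}\sum_\theta\ell\,\omega_{Q,\theta}^4.$$
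In the second step we fixed $a_3$, absorbed $a_3$ and the vectors $b_\theta$ into a shear, and used (\ref{est:L4}). Since $\sum_Q\omega_{Q,\theta}^4\lesssim1$ for each $\theta$, we obtain
\begin{equation}
B([0,1])\lesssim\lambda^{-2/3+\ep}.
\label{est:B}
\end{equation}

\paragraph{\textmd{\textit{Low frequencies}}}
Fix an even smooth function $\chi$, equal to~1 on $[-1,1]$ and supported in $[-2,2]$. For a dyadic interval $J$ with $|J|\geq\ell$, let $\nu:=|J|/\ell$ and $\mu_J:=C_0\lambda/\nu^2$. Let $T_J$ be the Fourier multiplier with symbol
$$\chi\left(\frac{c_0(\xi,t_J)}{\mu_J}\right)\chi\left(\frac{c_1(\xi,t_J)}{\mu_J|J|}\right).$$
Thus $T_J$ is the integral, against a fixed Schwartz function of $(s_0,s_1)$, of the translations by the polynomials
$$\frac1{\mu_J}\left(s_0+s_1\frac{t-t_J}{|J|}\right).$$

Let $\theta\subseteq J$. We rescale $J$ to $[0,1]$ and we dilate $y$ by $\mu_J$. Then $\theta$ has length $1/\nu$, and any shear of $f$ becomes an element of $\B_{\lambda/\mu_J}$. By (\ref{est:L2}), at every point the integral of the above translates of $e_\theta$ over any unit square of the $(s_0,s_1)$ plane is
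$$\lesssim\nu^2\cdot\frac1\nu\cdot\frac{\mu_J}\lambda\lesssim\frac1\nu.$$
Since $J$ contains $\nu$ intervals $\theta$, we conclude that
\begin{equation}
\|T_JE_J\|_\infty\lesssim1.
\label{est:low}
\end{equation}

\paragraph{\textmd{\textit{High frequencies}}}
Let $J\in\D_d$, and let $J^*$ be its dyadic parent, so that $\mu_{J^*}=\mu_J/4$. We claim that
$$v_J:=(T_J-T_{J^*})E_J$$
satisfies the hypothesis of Theorem~\ref{thm:GM} with $m=1$, $\mu=\mu_J$ and an absolute constant $\Gamma$.

Consider a frequency of the summand that corresponds to $\theta\subseteq J$. The cutoffs and (\ref{eqn:base}) give $|c_j(\xi,t_\theta)|\lesssim\mu_Jd^j$ for $j=0,1$. For $j=2,3$ the same bound follows from (\ref{est:support}), because $C_0\lambda\ell^j\leq\mu_Jd^j$. By (\ref{eqn:base}) these bounds also hold at $t_J$. Finally, both symbols equal~1 where $|c_0|\leq\mu_J/4$ and $|c_1(\xi,t_J)|\leq\mu_Jd/4$. This proves the claim.

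Now let $J$ range over the elements of $\D_d$ contained in a larger dyadic interval $I$. Each $|v_J|$ is bounded by a constant times an average of translates of $E_J$. Hence Minkowski's inequality, for the product of the averaging measures, gives
$$\Big\|\sum_J|v_J|\Big\|_4^4\lesssim A(I)\qquad\text{and}\qquad\|v_J\|_4^4\lesssim A(J).$$
Moreover $\sum|v_J|^2\leq(\sum|v_J|)^{2/3}(\sum|v_J|^4)^{1/3}$. Thus Theorem~\ref{thm:GM} and H\"older's inequality yield
\begin{equation}
\Big\|\sum_Jv_J\Big\|_4^4\lesssim\lambda^\ep A(I)^{1/3}\Big(\sum_JA(J)\Big)^{2/3}.
\label{est:high}
\end{equation}

\paragraph{\textmd{\textit{Iteration}}}
Fix a small $\delta>0$, and let $R\in[\lambda^\delta,2\lambda^\delta)$ be a power of~2. If $|I|\leq R\ell$, then $E_I\lesssim R$, and hence $A(I)\lesssim R^2B(I)$. If $|I|>R\ell$, we use that $T_\theta E_\theta=E_\theta$ by (\ref{est:support}), and we write the telescopic sum
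$$E_I=\sum_{J\subseteq I,\ |J|=|I|/R}T_JE_J+\sum_{J\subseteq I,\ \ell\leq|J|<|I|/R}v_J.$$
The first sum is $\lesssim R$ by (\ref{est:low}), and the square of its $L^2$ norm is $\lesssim B(I)$ by Minkowski's inequality. The second sum involves $O(\log\lambda)$ lengths, and to each of them we apply (\ref{est:high}). We take the supremum over $(b_\theta)$, and we absorb $A(I)^{1/3}$ by Young's inequality. The result is
$$A(I)\lesssim R^2B(I)+\lambda^\ep\sum_{J\subseteq I,\ \ell\leq|J|<|I|/R}A(J).$$
Therefore the numbers $A_d:=\sum_{I\in\D_d}A(I)$ satisfy
$$A_d\leq C_\delta R^2B([0,1])+C_\delta\lambda^{\delta^2}\max_{\ell\leq d'<d/R}A_{d'},$$
where the last term is absent if $d\leq R\ell$. After at most $1/\delta$ steps we obtain $A_1\lesssim\lambda^{3\delta}B([0,1])$. Since $\delta$ is arbitrary, this and (\ref{est:B}) prove (\ref{est:goal}).
\end{proof}

\subsection{Nondegenerate families of curves}

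We denote divided differences, possibly with repeated nodes, by $Y[t_0,\ldots,t_j]$.

\begin{defn}[Nondegenerate family]\label{defn:family}
Let $k\geq3$, let $T\leq1$ be a power of~2, and let $Z=Z_0\times Z'\subseteq\re\times\re^k$ be a closed cube, with points $z=(y_0,b)$. A family of functions $Y_z:[0,T]\to\re$ is \emph{nondegenerate of order $k$} if
\begin{itemize}
\item for each $j\leq k$ the function $(t,z)\mapsto Y_z^{(j)}(t)$ is of class $C^1$ on $[0,T]\times Z$,
\item for all nodes $t_0,\ldots,t_k$ in $[0,T]$ the map $z\mapsto(Y_z[t_0,\ldots,t_j])_{j=0}^k$ is injective, and its Jacobian determinant is bounded away from zero, uniformly in the nodes.
\end{itemize}
\end{defn}

\begin{prop}[H\"older continuity of the integrals]\label{prop:typical}
Let $n\geq6$, let $Y_z$ be nondegenerate of order $k:=n-3$, and let $h:\re^2\to\re$ be continuous with compact support.

Then for almost every $b\in Z'$, and for every $\alpha\in(0,\alpha_n)$, the functions
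$$y_0\mapsto\int_Jh(t,Y_{y_0,b}(t))\,dt$$
are $\alpha$-H\"older continuous on $Z_0$, uniformly with respect to the interval $J\subseteq[0,T]$.
\end{prop}

\begin{proof}
Let $f\in\B_\lambda$, with $\lambda$ large. For an interval $I$ and a curve $Y$ we set
$$\M_I(f,Y):=\sup_{J\subseteq I}\left|\int_Jf(t,Y(t))\,dt\right|,$$
where $J$ ranges over all subintervals. We shall use that, by integration by parts,
\begin{equation}
\sup_{J\subseteq I}\left|\int_J\omega u\right|\leq\left(\sup_I|\omega|+\int_I|\omega'|\right)\sup_{J\subseteq I}\left|\int_Ju\right|.
\label{est:parts}
\end{equation}

\paragraph{\textmd{\textit{Reduction to jets}}}
Let $3\leq j\leq k$, and let $d$ be the largest power of~2 not exceeding $\lambda^{-1/(j+1)}$. We claim that there are functions $N_I\geq0$ on $\re^{j+1}$, one for each $I\in\D_d$ contained in $[0,T]$, such that
\begin{gather}
\M_I(f,Y_z)\leq N_I\big(Y_z(t_I),\ldots,Y_z^{(j)}(t_I)\big),
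\label{est:jet}\\
\sum_I\|N_I\|_2^2\lesssim\lambda^{-1+\ep},\qquad\qquad\sum_I\|N_I\|_7^7\lesssim\lambda^{-3+\ep}.
\label{est:N}
\end{gather}

We start with cubics. Let $F_J(a):=\int_Jf(t,a\cdot\gamma(t))\,dt$. For disjoint intervals $J$ one has $\sum|F_J|^7\leq\mathbb E|\sum\pm F_J|^7$. Hence, on any fixed bounded set of values of $a$, Proposition~\ref{prop:L7} gives $\sum\int|F_J|^7\lesssim\lambda^{-3+\ep}$, while (\ref{est:L2}) gives $\sum\int|F_J|^2\lesssim\lambda^{-1}$. Every interval is the union of $O(\log\lambda)$ dyadic intervals of length at least $1/\lambda$, and of a set of measure $O(1/\lambda)$. Consequently, for $r\in\{2,7\}$,
$$\M_I(f,a\cdot\gamma)^r\lesssim\lambda^{-r}+(\log\lambda)^{r-1}\sum_{J\subseteq I\text{ dyadic},\ |J|\geq1/\lambda}|F_J(a)|^r.$$
Thus the functions $a\mapsto\M_I(f,a\cdot\gamma)$ satisfy (\ref{est:N}) on bounded sets.

The same is true of $\zeta\mapsto\M_I(f,P_{I,\zeta})$, where $P_{I,\zeta}(t):=\sum_{i\leq j}\zeta_i(t-t_I)^i/i!$. Indeed, for fixed $\zeta_4,\ldots,\zeta_j$ the terms of higher degree form a piecewise polynomial shear. On each $I$, the first four coefficients are related to $a$ by a bounded linear map with determinant~1.

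Now let $\zeta$ be the $j$-jet of $Y_z$ at $t_I$, which lies in a fixed bounded set. The function $\rho:=2\lambda(Y_z-P_{I,\zeta})$ satisfies $|\rho|\leq C$ and $|\rho'|\leq C/d$ on $I$. Since $f(t,\cdot)$ is entire,
$$f(t,Y_z)=\sum_{i\geq0}\frac{\rho^i}{i!}f_i(t,P_{I,\zeta}).$$
By (\ref{est:parts}), inequality (\ref{est:jet}) holds with
$$N_I(\zeta):=\sum_{i\geq0}\frac{(i+1)C^i}{i!}\M_I(f_i,P_{I,\zeta})$$
on that bounded set, and $N_I:=0$ elsewhere. Since $f_i\in\B_\lambda$, Minkowski's inequality gives (\ref{est:N}).

\paragraph{\textmd{\textit{Whole curves}}}
We write $\M_I(z):=\M_I(f,Y_z)$, and we claim that
\begin{equation}
\|\M_{[0,T]}\|_{L^7(Z)}\lesssim\lambda^{-\alpha_n-1/7+\ep}.
\label{est:whole}
\end{equation}
Take $j=k$, so that $d$ is comparable to $\lambda^{-1/(n-2)}$. By nondegeneracy, the $k$-jet at $t_I$ maps the Lebesgue measure on $Z$ to a measure with bounded density. Hence
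\begin{equation}
\sum_{I}\int_Z\M_I^7\,dz\lesssim\lambda^{-3+\ep}.
\label{est:narrow}
\end{equation}
Since $\M_{[0,T]}^7\leq d^{-6}\sum_I\M_I^7$, this proves (\ref{est:whole}) when $n<5490$.

When $n\geq5490$ we remove the factor $d^{-6}$ by a broad-narrow decomposition (cf.~\cite{BG}). For each $z$ we select $I_1,\ldots,I_4$ in turn. Each of them maximizes $\M_I(z)$ among the intervals at distance at least $d$ from those already selected. The first three choices exclude at most nine intervals. Thus, with $W:=\M_{I_4}$,
$$\M_{[0,T]}\leq9\max_I\M_I+d^{-1}W,\qquad\qquad W^8\leq\prod_{i=1}^4\M_{I_i}^2.$$
By (\ref{est:narrow}), the $L^7$ norm of the maximum is $\lesssim\lambda^{-3/7+\ep}$.

In order to estimate $W$, we use (\ref{est:jet}) with $j=7$. The corresponding intervals have length comparable to $\lambda^{-1/8}$. By the Cauchy--Schwarz inequality,
$$W^8\lesssim\lambda^{1/2}\sum_{J_1,\ldots,J_4}\prod_{i=1}^4\M_{J_i}^2,$$
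where the sum runs over all quadruples of such intervals with mutual distances at least $d$. Given a quadruple, we take as the first 32 nodes in Definition~\ref{defn:family} the points $t_{J_i}$, each repeated eight times. The first 32 divided differences have a bounded joint density. The four 7-jets are obtained from them by a triangular linear map, whose determinant is a constant times $\prod_{i<i'}(t_{J_i}-t_{J_{i'}})^{64}$. The joint density of the four jets is therefore $\lesssim d^{-384}$, and (\ref{est:N}) gives
$$\int_ZW^8\,dz\lesssim\lambda^{1/2}d^{-384}\lambda^{-4+\ep}.$$
It follows that $\|d^{-1}W\|_7\lesssim d^{-49}\lambda^{-7/16+\ep}$. This is $\lesssim\lambda^{-3/7+\ep}$, because $49/(n-2)\leq1/112=7/16-3/7$. The proof of (\ref{est:whole}) is complete.

\paragraph{\textmd{\textit{From most curves to all curves}}}
Let $\Phi_J(y_0,b):=\int_Jf(t,Y_{y_0,b}(t))\,dt$. From (\ref{est:parts}) with $\omega=\partial_{y_0}Y$ we get
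\begin{equation}
|\partial_{y_0}\Phi_J|\lesssim\lambda\,\M_{[0,T]}(f_1,Y_z).
\label{est:der}
\end{equation}
Moreover
$$\sup_{y_0\in Z_0}|\Phi_J|^7\lesssim\int_{Z_0}\left(|\Phi_J|^7+|\Phi_J|^6|\partial_{y_0}\Phi_J|\right)dy_0.$$
We take the supremum over $J$, integrate in $b$, and apply H\"older's inequality and (\ref{est:whole}) to $f$ and $f_1$. For $Sf(b):=\sup_{y_0,J}|\Phi_J(y_0,b)|$ we obtain
\begin{equation}
\|Sf\|_{L^7(Z')}\lesssim\lambda^{-\alpha_n+\ep}.
\label{est:S}
\end{equation}

Finally, we decompose $h$ by Littlewood--Paley projections in $y$. We get a part that is Lipschitz in $y$, plus a uniformly convergent series $C\sum_\lambda f^\lambda$ over large dyadic $\lambda$, with $f^\lambda\in\B_\lambda$. Let $\alpha\in(0,\alpha_n)$. By (\ref{est:S}), the series $\sum_\lambda\lambda^\alpha(Sf^\lambda+Sf_1^\lambda)(b)$ converges for almost every $b$. For such $b$, by (\ref{est:der}), the contributions of $f^\lambda$ at two points $y_0$ and $y_0'$ differ by at most
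$$C_b\lambda^{-\alpha}\min\{1,\lambda|y_0-y_0'|\}.$$
The sum over $\lambda$ is at most $C_b'|y_0-y_0'|^\alpha$. Letting $\alpha\to\alpha_n$ along a sequence, we obtain the conclusion.
\end{proof}

\begin{rmk}
Theorem~\ref{thm:GM} is used only in Proposition~\ref{prop:L7}. With (\ref{est:L4}) in place of that proposition, the argument used for $n<5490$ gives Proposition~\ref{prop:typical}, and hence Theorem~\ref{thm:existence}, with the smaller positive exponent $\frac14-\frac3{4(n-2)}$.
\end{rmk}

\section{Existence of embeddings (proof of Theorem~\ref{thm:existence})}\label{sec:existence}

From now on $k:=n-3\geq3$, and the coordinates are $(x,y)$. We set
$$\kappa:=(-K\det g)^{1/2},\qquad w:=\log\kappa,\qquad h:=\partial_y^{k+1}w.$$
Thus $w\in C^{k+1}$ and $h$ is continuous. For a function $q$ we write $D_q:=\partial_x+q\partial_y$, and we call \emph{$q$-curves} the solutions of $Y'=q(x,Y)$.

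\subsection{The classical reduction}

By Bonnet's theorem, a form $L\,dx^2+2M\,dx\,dy+N\,dy^2$ of class $C^1$ is locally the second fundamental form of an isometric immersion if and only if it satisfies the Gauss equation $LN-M^2=-\kappa^2$ and the Codazzi equations
\begin{align*}
L_y-M_x&=\Gamma^1_{12}L+(\Gamma^2_{12}-\Gamma^1_{11})M-\Gamma^2_{11}N,\\
M_y-N_x&=\Gamma^1_{22}L+(\Gamma^2_{22}-\Gamma^1_{12})M-\Gamma^2_{12}N.
\end{align*}
If the form is of class $C^{k,\alpha}$, then the frame that solves the Gauss--Weingarten system is of class $C^{k+1,\alpha}$, and hence $X\in C^{n-1,\alpha}$.

We pass to the usual Riemann invariants (see~\cite{Poznyak,HanHong}), namely the slopes of the asymptotic directions. Where $N\neq0$, the solutions of the Gauss equation correspond to the pairs $p\neq q$ through
\begin{equation}
(L,M,N)=\frac\kappa{p-q}(2pq,-p-q,2),\qquad p=\frac{\kappa-M}N,\qquad q=\frac{-\kappa-M}N.
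\label{defn:pq}
\end{equation}
From $M+pN=\kappa$ and $L+pM=-\kappa p$ we obtain
$$(L_y-M_x)+p(M_y-N_x)=ND_qp-D_p\kappa.$$
In the same way, the combination with $q$ in place of $p$ equals $ND_pq+D_q\kappa$. Hence the Codazzi equations are equivalent to
\begin{equation}
D_qp=\frac{p-q}2D_pw+\mathcal R(p,q),\qquad
D_pq=\frac{q-p}2D_qw+\mathcal R(q,p),
\label{eqn:system}
\end{equation}
where $\mathcal R$ is a polynomial whose coefficients are linear combinations of Christoffel symbols.

\subsection{The top order equations}

\begin{lemma}\label{lemma:top}
Let $(p,q)$ be a solution of class $C^k$ to (\ref{eqn:system}), and let
$$u:=\partial_y^kp-\frac{p-q}2\partial_y^kw,\qquad\qquad v:=\partial_y^kq-\frac{q-p}2\partial_y^kw.$$
Then $u$ is of class $C^1$ along $q$-curves, $v$ is of class $C^1$ along $p$-curves, and
\begin{equation}
\begin{aligned}
D_qu&=\tfrac12(p-q)^2h+m_1u+m_2v+m_3,\\
D_pv&=\tfrac12(p-q)^2h+m_4u+m_5v+m_6.
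\end{aligned}
\label{eqn:top}
\end{equation}
The $C^1$ norms of $m_1,\ldots,m_6$ are controlled by the $C^k$ norms of $p$ and $q$, and by the $C^{k+1}$ norms of $w$ and of the Christoffel symbols.
\end{lemma}

\begin{proof}
We differentiate the first equation in (\ref{eqn:system}) $k$ times in $y$, the last time in the sense of distributions. We obtain
$$D_q\partial_y^kp=\frac{p-q}2D_p\partial_y^kw+\ldots$$
The omitted terms are affine in $(\partial_y^kp,\partial_y^kq)$. Their coefficients contain at most $k-1$ derivatives of $p$ and $q$, and at most $k$ derivatives of $w$ and of the Christoffel symbols, and so they are of class $C^1$. Since $D_p=D_q+(p-q)\partial_y$ and $\partial_y^kw\in C^1$, this gives the first equation in (\ref{eqn:top}) in the sense of distributions. Both $u$ and the right-hand side are continuous. After a $C^1$ change of variables that straightens the $q$-curves, we see that the equation holds along each of them. The second equation is symmetric.
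\end{proof}

Let $Y_1$ and $Y_2$ be two $q$-curves on an interval $I$, with $|Y_1-Y_2|\leq\delta$. For a continuous function $f$ we set
$$[f]:=\sup_{J\subseteq I}\left|\int_J\big(f(t,Y_1(t))-f(t,Y_2(t))\big)\,dt\right|.$$
If $m\in C^1$, then $m(t,Y_2)=m(t,Y_1)+O(\delta)$. Thus (\ref{est:parts}) with $\omega(t)=m(t,Y_1(t))$ gives
\begin{equation}
[mf]\leq C\|m\|_{C^1}\big([f]+\delta\|f\|_\infty\big),
\label{est:weight}
\end{equation}
where $C$ depends only on upper bounds for $|q|$ and $|I|$. The same holds for $p$-curves.

\subsection{Construction of the embedding}

\paragraph{\textmd{\textit{A family of classical solutions}}}
For small parameters $b',b\in\re^k$ we solve (\ref{eqn:system}) with data
$$p(0,y)=1+\sum_{j<k}b'_j\frac{y^j}{j!},\qquad\qquad q(0,y)=-1+\sum_{j<k}b_j\frac{y^j}{j!}.$$
The system is diagonal and has coefficients of class $C^k$. The method of characteristics~\cite{Douglis,HW} gives a solution of class $C^k$ in $(x,y,b',b)$ near zero. The parameters do not affect that method. Indeed, each derivative of order $j\leq k$ in $(y,b',b)$ again solves a transport equation, whose source contains only derivatives of $(p,q)$ of order at most $j$. We may assume that $|p|,|q|\leq2$ and $p-q\geq1$.

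\paragraph{\textmd{\textit{Nondegeneracy}}}
Let $Y(t)$ be the $q$-curve with $Y(0)=y_0$. For $j\leq k-1$, the function $Y^{(j+1)}(t)=(D_q^jq)(t,Y(t))$ is of class $C^1$ in $(t,y_0,b',b)$. Using (\ref{eqn:system}) and $D_q=D_p+(q-p)\partial_y$, we find by induction that
$$D_q^jq=(q-p)^j\partial_y^jq+\Psi_j,$$
where $\Psi_j$ is a function of $x$, $y$ and of $\partial_y^ip$, $\partial_y^iq$ with $i<j$. Therefore, at $(t,y_0,b',b)=0$, the Jacobian matrix $\Xi$ of
$$(y_0,b)\mapsto\big(Y(t),Y'(t),\ldots,Y^{(k)}(t)\big)$$
is triangular, with diagonal $1,1,-2,\ldots,(-2)^{k-1}$.

By the Hermite--Genocchi formula, $j!\,Y[t_0,\ldots,t_j]$ is the average of $Y^{(j)}$ with respect to a probability measure on $[0,T]$ that depends only on the nodes. If $T$, $|b'|$ and the cube $Z$ centered at zero are small, then the Jacobian matrix of these $k+1$ averages is uniformly as close to $\Xi$ as we wish. Since $Z$ is convex, the corresponding map is injective. Hence, for every small $b'$, the $q$-curves form a nondegenerate family of order $k$.

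\paragraph{\textmd{\textit{Choice of the data}}}
We cut off $h$ away from the origin, and we apply Proposition~\ref{prop:typical}. Its conclusion holds for the $q$-curves for every small $b'$ and almost every small $b$. The same argument applies to the $p$-curves, with $b$ and $b'$ exchanged, and to negative values of $x$. By Fubini's theorem, almost every small pair $(b',b)$ has all four properties. We fix such a pair, and we let $\alpha\in(0,\alpha_n)$.

\paragraph{\textmd{\textit{Regularity}}}
Let us consider the triangle $\{x\geq0,\ |y|\leq r_0-2x\}$, where $r_0>0$ is small and independent of $\alpha$. Let $\omega(x,\cdot)$ be the sum of the moduli of continuity of $u(x,\cdot)$ and $v(x,\cdot)$ on its section at $x$.

Take two points of that section at distance at most $\delta\leq1$. The $q$-curves through them, followed backwards, remain in the triangle and within distance $C\delta$ of each other. So do the $p$-curves. By the choice of the data and (\ref{est:weight}), in both cases $[(p-q)^2h]\leq C\delta^\alpha$. Moreover $u(0,\cdot)$ and $v(0,\cdot)$ are of class $C^1$. Integrating (\ref{eqn:top}), we obtain
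$$\omega(x,\delta)\leq C\delta^\alpha+C\int_0^x\omega(t,C\delta)\,dt\leq C\delta^\alpha+C'\int_0^x\omega(t,\delta)\,dt,$$
where the last step uses the subadditivity of moduli of continuity. Gronwall's lemma gives $\omega(x,\delta)\leq C\delta^\alpha$. The same is true for $x\leq0$. Since $u$ and $v$ are Lipschitz along their own curves, they are of class $C^{0,\alpha}$ in $(x,y)$ near the origin. Hence so are $\partial_y^kp$ and $\partial_y^kq$.

For $1\leq j\leq k$, system (\ref{eqn:system}) shows that
$$\partial_x^j\partial_y^{k-j}p+q\,\partial_x^{j-1}\partial_y^{k-j+1}p\in C^1,$$
and symmetrically for $q$. By induction on $j$, all derivatives of order $k$ of $p$ and $q$ are of class $C^{0,\alpha}$. The form (\ref{defn:pq}) is thus of class $C^{k,\alpha}$, and Bonnet's theorem gives the required embedding.\qed

\section{Counterexamples (proof of Theorem~\ref{thm:counter})}\label{sec:counter}

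The construction rests on a single oscillating function that resonates with every slope field in a bounded subset of $C^k$.

\begin{prop}[Resonant block]\label{prop:block}
Let $n\geq6$, $k:=n-3$, $\tau\in(\beta_n,1/2)$ and $A\geq1$. Let $\Omega$ be a closed square.

Then there are constants $c,C>0$ and, for every large $\lambda$, a smooth function $\phi_\lambda$ supported in the interior of $\Omega$ with the following properties.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item One has $\|\phi_\lambda\|_{C^n}\leq C$.
\item For every $q$ with $\|q\|_{C^k(\Omega)}\leq A$ there are two $q$-curves $Y_1$ and $Y_2$ in $\Omega$, defined on an interval $I$, such that $|Y_1-Y_2|\leq C/\lambda$ and
\begin{equation}
\left|\int_I\big(\partial_y^n\phi_\lambda(x,Y_1(x))-\partial_y^n\phi_\lambda(x,Y_2(x))\big)\,dx\right|\geq c\lambda^{-\tau}.
\label{th:block}
\end{equation}
\end{enumerate}
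\end{prop}

\subsection{Heuristics for Proposition~\ref{prop:block}}

This subsection explains the exponent and is not used in the proof. Let $\lambda^{-1/3}\ll\ell\ll\lambda^{-1/4}$. Two smooth curves through a point stay within $1/\lambda$ of each other for a length $\ell$ when their $j$-th derivatives agree up to $(\lambda\ell^j)^{-1}$ for $j=1,2,3$.

In a cell of size $\ell$ we can place a fan of crests that contains all slopes, but only one value of the second and of the third derivative. If these two values are chosen at random, they match a given foliation with probability about $\lambda^{-2}\ell^{-5}$. There are $\ell^{-2}$ cells, so a match is expected when $\ell^7\ll\lambda^{-2}$.

In order to handle all foliations at once, we use only the cells in a square of size $\lambda^{-1/k}$, where slope fields are essentially polynomials. This is the reason for the correction of order $1/n$ in $\beta_n$.

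\subsection{Proof of Proposition~\ref{prop:block}}

We may assume that $\Omega$ is centered at the origin. We set
$$\ell:=\lambda^{-\tau},\qquad\delta:=\lambda^{-1/k},\qquad\eta:=1/\log\lambda.$$
Since $\tau>\beta_n>\max\{1/k,1/4\}$, both $\ell/\delta$ and $\lambda\ell^4$ tend to zero.

\paragraph{\textmd{\textit{A finite set of slope fields}}}
Let $\mathcal N$ be the set of polynomials in $(x,y)$ of degree less than $k$ with coefficients in $\lambda^{-1}\mathbb Z\cap[-A-1,A+1]$. It has at most $\lambda^C$ elements. By Taylor's formula, each admissible $q$ differs from some $\widetilde q\in\mathcal N$ by $O(1/\lambda)$ on $[-2\delta,2\delta]^2$. In this square, the derivatives of orders $1$ to $4$ of all $\widetilde q$-curves are bounded by a constant $A_1\geq1$ that depends only on $A$ and $k$.

\paragraph{\textmd{\textit{Definition of the fans}}}
Let $z=(x_z,y_z)$ range over a square grid in $[-\delta,\delta]^2$ with spacing $10A_1\ell$. The grid has $\gtrsim(\delta/\ell)^2$ points. To each of them we attach two numbers $r_z,s_z\in[-A_1,A_1]$, to be chosen below. Fix a smooth function $\chi$, supported in $(1/2,3)\times(-4A_1,4A_1)$ and equal to~1 near $[1,2]\times[-3A_1,3A_1]$. With $t:=x-x_z$, we define
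\begin{gather*}
\Phi_z:=\frac{\lambda\ell}t\left(y-y_z-\frac{r_zt^2}2-\frac{s_zt^3}6\right),\\
\phi_\lambda:=\sum_z\chi\left(\frac t\ell,\frac{y-y_z}\ell\right)\left(\frac t{\lambda\ell}\right)^n\cos\left(\Phi_z-\frac{n\pi}2\right).
\end{gather*}
The summands have disjoint supports. On each support, the derivatives of order $j\geq1$ of $\Phi_z$ are $O(\lambda\ell^{1-j})$, and those of the amplitude are $O(\lambda^{-n}\ell^{-j})$. Since $\lambda\ell\geq1$, statement~(1) follows. As $\Phi_z$ is affine in $y$, we have
\begin{equation}
\partial_y^n\phi_\lambda=\cos\Phi_z\qquad\text{if }\ell\leq t\leq2\ell\text{ and }|y-y_z|\leq3A_1\ell.
\label{eqn:cos}
\end{equation}

\paragraph{\textmd{\textit{Choice of $r_z$ and $s_z$}}}
We take all these numbers independent and uniformly distributed in $[-A_1,A_1]$. We say that $z$ \emph{matches} $\widetilde q\in\mathcal N$ if the $\widetilde q$-curve $\widetilde Y$ through $z$ satisfies
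$$|\widetilde Y''(x_z)-r_z|\leq\frac\eta{\lambda\ell^2}\qquad\text{and}\qquad|\widetilde Y'''(x_z)-s_z|\leq\frac\eta{\lambda\ell^3}.$$
For fixed $\widetilde q$ these events are independent, and each has probability $\gtrsim\eta^2\lambda^{2\tau-1}\min\{1,\lambda^{3\tau-1}\}$. The sum of their probabilities is
$$\gtrsim\eta^2\min\big\{\lambda^{4\tau-1-2/k},\lambda^{7\tau-2-2/k}\big\}.$$
Both exponents are positive, because $\tau>2/7+1/(2k)$. Hence, for some $c'>0$, the probability that some element of $\mathcal N$ has no match is at most $\lambda^C\exp(-\lambda^{c'})$, which is less than~1 for large $\lambda$. We fix a choice for which every element of $\mathcal N$ has a match.

\paragraph{\textmd{\textit{Resonance}}}
Given $q$, let $\widetilde q\in\mathcal N$ be its approximation, and let $z$ match $\widetilde q$. For $\sigma\in[0,1]$, let $Y^\sigma$ be the $q$-curve with $Y^\sigma(x_z)=y_z+\sigma/\lambda$. By Gronwall's lemma,
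$$Y^\sigma=\widetilde Y+\frac\sigma\lambda+O\left(\frac\ell\lambda\right)\qquad\text{for }0\leq t\leq2\ell.$$
On $I:=[x_z+\ell,x_z+2\ell]$ these curves are within $C/\lambda$ of each other, and they lie in the region of (\ref{eqn:cos}). With $\vartheta:=\lambda\ell\,\widetilde Y'(x_z)$, Taylor's formula gives
$$\Phi_z(x,Y^\sigma(x))=\vartheta+\frac{\sigma\ell}t+O(\eta+\lambda\ell^4+\ell).$$
Therefore, uniformly in $q$ and $\sigma$,
$$\frac1\ell\int_I\partial_y^n\phi_\lambda(x,Y^\sigma(x))\,dx=\int_1^2\cos\left(\vartheta+\frac\sigma s\right)ds+o(1).$$
The first two derivatives of the last integral at $\sigma=0$ are $-\sin\vartheta\log2$ and $-(\cos\vartheta)/2$, so it is never constant in $\sigma$. By continuity and periodicity in $\vartheta$, its oscillation over $\sigma\in[0,1]$ is bounded from below by a positive absolute constant. Two suitable values of $\sigma$ give (\ref{th:block}).\qed

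\subsection{From Proposition~\ref{prop:block} to Theorem~\ref{thm:counter}}

It is enough to treat one exponent $\alpha\in(\beta_n,1/2)$, and then to let $\alpha\to\beta_n$ along a sequence.

\paragraph{\textmd{\textit{Countably many closed sets}}}
Fix a linear coordinate system with rational matrix, a closed square $\Omega$ with rational vertices in these coordinates and contained in the open disk, and an integer $A_0\geq1$. Let $\mathcal F$ be the set of all $g\in\G^n$ that have an isometric immersion $X:\Omega\to\re^3$ with
$$\|X\|_{C^{n-1,\alpha}(\Omega)}\leq A_0\qquad\text{and}\qquad|N|\geq1/A_0\quad\text{in }\Omega.$$
This set is closed by the Ascoli theorem. Since $K<0$, the second fundamental form of an immersion vanishes at no point, and so at each point some rational direction is not asymptotic. Hence every metric with an immersion of class $C^{n-1,\alpha}$ on some open set belongs to one of these countably many sets. It remains to show that $\mathcal F$ has empty interior.

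\paragraph{\textmd{\textit{Construction of the metrics}}}
Assume the contrary. Then the interior of $\mathcal F$ contains a metric $g$ of class $C^\infty$. By (\ref{defn:pq}), there is a constant $A$ such that every metric close to $g$ has a solution of (\ref{eqn:system}) in $\Omega$ with
\begin{equation}
\|p\|_{C^{k,\alpha}}+\|q\|_{C^{k,\alpha}}\leq A\qquad\text{and}\qquad|p-q|\geq1/A.
\label{est:pq}
\end{equation}
We fix $\tau\in(\beta_n,\alpha)$, we take $\phi_\lambda$ from Proposition~\ref{prop:block}, and we set
$$g_\lambda:=g+\frac{\phi_\lambda}{\log\lambda}\,dx^2.$$
Since $g_\lambda\to g$ in $C^n$, for large $\lambda$ the metric $g_\lambda$ has a solution $(p,q)$ that satisfies (\ref{est:pq}).

For every metric one has
$$\kappa^2=\tfrac12\partial_y^2g_{11}-\partial_x\partial_yg_{12}+\tfrac12\partial_x^2g_{22}+\mathcal Q(g,\nabla g),$$
where $\mathcal Q$ is a smooth function. Thus the functions $\kappa$ and $h$ associated with $g_\lambda$ satisfy
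\begin{equation}
\frac{\partial_y^n\phi_\lambda}{\log\lambda}=4\kappa^2h+\rho_\lambda.
\label{eqn:h}
\end{equation}
The remainder $\rho_\lambda$ involves only the smooth metric $g$ and at most $n-1$ derivatives of $\phi_\lambda$. It is therefore bounded in $C^1$, independently of $\lambda$.

\paragraph{\textmd{\textit{Conclusion}}}
Let $Y_1$ and $Y_2$ be the two $q$-curves provided by Proposition~\ref{prop:block}, and let $[\,\cdot\,]$ refer to them. By (\ref{est:pq}), the functions $u$ and $v$ of Lemma~\ref{lemma:top} are bounded in $C^{0,\alpha}$, and the coefficients $m_i$ are bounded in $C^1$. We integrate the first equation in (\ref{eqn:top}) along the two curves, over any subinterval of $I$, and we subtract. We find
$$[(p-q)^2h]\lesssim\lambda^{-\alpha}.$$
Now we apply (\ref{est:weight}) with $m=4\kappa^2/(p-q)^2$, and we use (\ref{eqn:h}) and (\ref{th:block}). This yields
$$\frac{c\lambda^{-\tau}}{\log\lambda}\leq\frac{[\partial_y^n\phi_\lambda]}{\log\lambda}\leq[4\kappa^2h]+[\rho_\lambda]\lesssim\lambda^{-\alpha}.$$
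Since $\tau<\alpha$, this is impossible for large $\lambda$.\qed

\begin{thebibliography}{99}

\bibitem{BG}
\textsc{J.~Bourgain}, \textsc{L.~Guth}.
Bounds on oscillatory integral operators based on multilinear estimates.
\emph{Geom. Funct. Anal.} \textbf{21} (2011), 1239--1295.

\bibitem{CG}
\textsc{R.~Catellier}, \textsc{M.~Gubinelli}.
Averaging along irregular curves and regularisation of ODEs.
\emph{Stochastic Process. Appl.} \textbf{126} (2016), 2323--2366.

\bibitem{CGY}
\textsc{M.~Chen}, \textsc{S.~Guo}, \textsc{T.~Yang}.
A multi-parameter cinematic curvature. Preprint, 2023.

\bibitem{DGCS}
\textsc{F.~Colombini}, \textsc{E.~De~Giorgi}, \textsc{S.~Spagnolo}.
Sur les \'equations hyperboliques avec des coefficients qui ne d\'ependent que du temps.
\emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)} \textbf{6} (1979), 511--559.

\bibitem{Douglis}
\textsc{A.~Douglis}.
Some existence theorems for hyperbolic systems of partial differential equations in two independent variables.
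\emph{Comm. Pure Appl. Math.} \textbf{5} (1952), 119--154.

\bibitem{GLMX}
\textsc{C.~Gao}, \textsc{B.~Liu}, \textsc{C.~Miao}, \textsc{Y.~Xi}.
Square function estimates and local smoothing for Fourier integral operators.
\emph{Proc. Lond. Math. Soc. (3)} \textbf{126} (2023), 1923--1960. arXiv:2010.14390.

\bibitem{GG}
\textsc{M.~Ghisi}, \textsc{M.~Gobbino}.
Optimal derivative loss for abstract wave equations.
\emph{Math. Ann.} \textbf{386} (2023), 455--494.

\bibitem{GM}
\textsc{L.~Guth}, \textsc{D.~Maldague}.
A sharp square function estimate for the moment curve in $\re^n$. arXiv:2309.13759.

\bibitem{GWZ}
\textsc{L.~Guth}, \textsc{H.~Wang}, \textsc{R.~Zhang}.
A sharp square function estimate for the cone in $\re^3$.
\emph{Ann. of Math. (2)} \textbf{192} (2020), 551--581.

\bibitem{HanHong}
\textsc{Q.~Han}, \textsc{J.-X.~Hong}.
\emph{Isometric embedding of Riemannian manifolds in Euclidean spaces}.
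Math. Surveys Monogr. 130, Amer. Math. Soc., 2006.

\bibitem{HW}
\textsc{P.~Hartman}, \textsc{A.~Wintner}.
On hyperbolic partial differential equations.
\emph{Amer. J. Math.} \textbf{74} (1952), 834--864.

\bibitem{Maldague}
\textsc{D.~Maldague}.
A sharp square function estimate for the moment curve in $\re^3$. arXiv:2210.17436.

\bibitem{Nash}
\textsc{J.~Nash}.
The imbedding problem for Riemannian manifolds.
\emph{Ann. of Math. (2)} \textbf{63} (1956), 20--63.

\bibitem{OpenAI}
\textsc{OpenAI}.
A smooth metric with no local isometric immersion into three-space.
Preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{Pogorelov}
\textsc{A.~V.~Pogorelov}.
An example of a two-dimensional Riemannian metric admitting no local realization in $E_3$.
\emph{Dokl. Akad. Nauk SSSR} \textbf{198} (1971), 42--43.

\bibitem{Poznyak}
\textsc{E.~G.~Poznyak}.
Isometric immersions of two-dimensional Riemannian metrics in Euclidean space.
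\emph{Russian Math. Surveys} \textbf{28} (1973), no.~4, 47--77.

\bibitem{Sabitov}
\textsc{I.~Kh.~Sabitov}.
The regularity of convex surfaces with a metric that is regular in H\"older classes.
\emph{Sibirsk. Mat. Zh.} \textbf{17} (1976), 907--915.

\bibitem{C2}
A smooth metric without local $C^2$ isometric immersions in $\re^3$. Preprint, arXiv:2612.41924.

\end{thebibliography}

\end{document}
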